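\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pr}{pr}

\title[Sharp inequalities in arbitrary codimension]{Sharp B\'ezout and
Khovanskii--Teissier inequalities for subvarieties with positive normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X_1,\dots,X_m$ be positive dimensional local complete intersections in a
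smooth complex projective $n$-fold, with codimensions $c_i$ adding up to $n$.
Suppose the normal bundle of $X_i$ stays nef after twisting by
$-\varepsilon_iH$, where $H$ is nef. We prove the sharp bound
$X_1\cdots X_m\ge \varepsilon_1^{c_1}\cdots\varepsilon_m^{c_m}H^n$, whatever
the position of the $X_i$. For proper intersections we also extend the
Khovanskii--Teissier inequality from divisors to subvarieties of any
codimension.
\end{abstract}
\maketitle

\section*{\rm Introduction}

This paper is concerned with lower bounds for the intersection number of
subvarieties in terms of their normal bundles alone. For divisors the answer is
given by the Hodge index theorem and by the Khovanskii--Teissier inequality
$$(D_1\cdots D_n)^n\ge (D_1^n)\cdots(D_n^n)\qquad (D_i\ \text{nef}),$$
see \cite{La} (Theorem 1.6.1). In higher codimension the weakest form of the
problem is a conjecture of Hartshorne (\cite{Ha2}, III.4.5): two submanifolds
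with ample normal bundles should meet when their dimensions allow it. This was
verified in homogeneous varieties (\cite{Lu}), in $\PP^2$-bundles over surfaces
(\cite{BPS}), in hypersurfaces under a curvature assumption (\cite{BDM}) and in
several classes of 4-folds (\cite{Pe}). Fulton and Lazarsfeld (\cite{FL1})
proved that the intersection number is positive once the subvarieties are known
to meet. They also showed that a subvariety with ample normal bundle need not
have a multiple that moves, so the methods used for divisors are not available.

We work over $\CC$, varieties are integral, and $N\langle D\rangle$ is the
twist of a vector bundle $N$ by a $\QQ$-divisor $D$ (\cite{La}, 6.2). Our
answer is contained in Theorems \ref{T:KT} and \ref{T:Bezout}, which we state
together.

\begin{thm}\label{T:main}
Let $Z$ be a smooth projective variety of dimension $n$. Let
$X_1,\dots,X_m\subset Z$ be local complete intersection subvarieties with
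codimensions $0<c_i<n$ and normal bundles $N_i$. Assume $c:=\sum c_i\le n$.

(1) Let $H$ be a nef $\QQ$-divisor on $Z$ and let $\varepsilon_i$ be positive
rational numbers such that every $N_i\langle-\varepsilon_iH\rangle$ is nef. Then
$$X_1\cdots X_m\cdot H^{n-c}\ \ge\
\varepsilon_1^{c_1}\cdots\varepsilon_m^{c_m}\,H^n .$$

(2) Suppose $c=n$ and $\bigcap X_i$ is finite or empty. Let $H_i$ be nef
$\QQ$-divisors on $Z$ such that every $N_i\langle-H_i\rangle$ is nef. Then
$$(X_1\cdots X_m)^n\ \ge\ (H_1^n)^{c_1}\cdots(H_m^n)^{c_m}.$$
\end{thm}

For general very ample divisors $X_i=H_i$, part (2) is the
Khovanskii--Teissier inequality. If all $N_i$ are ample, part (1) applies with
$H$ ample and $\varepsilon_i$ small, so $X_1,\dots,X_m$ have a common point.
The case $m=2$ of this consequence is Hartshorne's conjecture.

\begin{rem}
Both bounds are attained on every $Z$ and for all codimensions (Example
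\ref{E:sharp}). We have not been able to remove the finiteness assumption from
(2), except when the $H_i$ are proportional, which is the case covered by (1).
\end{rem}

\section{\rm Subvarieties of a product}

\begin{setup}\label{S:1} {\bf Setting up.}
Let $X$ be a closed subset of a projective variety $Y$ and let $c\ge1$. We call
$X$ {\it $c$-concave} if $H^j(Y\setminus X,L)$ is finite dimensional for all
$j\ge c$ and all line bundles $L$ on $Y$. Then the local cohomology
$H^j_X(Y,L)$ is finite dimensional for $j>c$.

A vector bundle $\NN$ on a projective scheme is called {\it $b$-ample} here if,
for each coherent sheaf $\mathcal F$, we have
$H^j(\mathcal F\otimes\Sym^l\NN)=0$ for $j>b$ and $l\gg0$. Ample bundles are
$0$-ample.
\end{setup}

The next lemma is a variant of Hartshorne's finiteness theorem in \cite{Ha1}.
We need it for singular $Y$ and arbitrary subschemes.

\begin{lem}\label{L:concave}
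Let $X\subsetneq Y$ be a closed subscheme of a projective variety, with ideal
$I$. Suppose $I/I^2$ is a quotient of $\NN^*$, where $\NN$ is a $b$-ample
bundle of rank $c$ on $X$. Then $X$ is $(c+b)$-concave.
\end{lem}
\begin{proof}
Let $p:P=\operatorname{Proj}_X\Sym\NN^*\to X$. For $l\ge c$ the only nonzero
direct image of $\OO_P(-l)$ is
$R^{c-1}p_*\OO_P(-l)=\Sym^{l-c}\NN\otimes\det\NN$. Hence
\begin{equation}\label{E:van}
H^j(P,\mathcal G(-l))=0\qquad (j\ge c+b,\ l\gg0)
\end{equation}
for all line bundles $\mathcal G=p^*A\otimes\OO_P(a)$. Every coherent sheaf on
$P$ is a quotient of a finite sum of these. So \eqref{E:van} holds for all
coherent $\mathcal G$, by descending induction on $j$.

Let $\widetilde Y$ be the blow-up of $I$, with exceptional divisor $G$. The
surjection $\Sym\NN^*\to\bigoplus I^l/I^{l+1}$ embeds $G$ in $P$, and
$\OO_G(G)=\OO_P(-1)|_G$. By \eqref{E:van}, the map
$H^j(\widetilde Y,L((l-1)G))\to H^j(\widetilde Y,L(lG))$ is onto for
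$j\ge c+b$ and $l\gg0$. The direct limit of these spaces is
$H^j(Y\setminus X,L)$, which is therefore finite dimensional.
\end{proof}

\begin{thm}\label{T:product}
For $1\le i\le m$, let $X_i$ be a nonempty $c_i$-concave subset of a projective
variety $Z_i$. Let $W\subset\prod Z_i$ be a closed subvariety that dominates
each factor. Assume
$$\dim\pr_S(W)\ge\sum_{i\in S}c_i\qquad\text{for all }S\subset\{1,\dots,m\},$$
where $\pr_S$ is the projection to $\prod_{i\in S}Z_i$. Then $W$ meets
$\prod X_i$.
\end{thm}
\begin{proof}
Suppose it does not. Put $n_i=\dim Z_i$ and $\nu=\sum n_i$. Let $R_i$ be the
homogeneous coordinate ring of $Z_i$ in some embedding. Put
$R=\bigotimes_\CC R_i$, a $\mathbb Z^m$-graded ring, and
$R_S=\bigotimes_{i\in S}R_i$. Let $\pp\subset R$ be the multihomogeneous prime
ideal of $W$, let $\Lambda=R_\pp$, and let $\kappa$ be its residue field. Let
$\Lambda_S$ be the localization of $R_S$ at $\pp\cap R_S$.

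Since $\pp\cap R_i=0$, the rings $\Lambda$ and $\Lambda_S$ are localizations of
tensor products of the fields $\operatorname{Frac}R_i$. So they are regular.
Also $\Lambda$ is flat over $\Lambda_S$, and
\begin{equation}\label{E:dim}
\dim\Lambda_S=\sum_{i\in S}n_i-\dim\pr_S(W)\le\sum_{i\in S}(n_i-c_i).
\end{equation}
For a graded module $M$, write
$M^\vee=\bigoplus_t\operatorname{Hom}_\CC(M_{-t},\CC)$. This is an exact
functor.

\smallskip
{\it Step 1. An exact complex.}
Let $C_i$ be the tensor product over $R_i$ of two complexes: the extended
\v Cech complex on homogeneous generators of the ideal $\mathfrak a_i$ of $X_i$,
and the \v Cech complex of the standard affine cover of the punctured cone over
$Z_i$. Its cohomology modules are
$$M_i^j=\bigoplus_{t\in\mathbb Z}H^j_{X_i}(Z_i,\OO(t)),\qquad 0\le j\le n_i .$$
The complex $C=\bigotimes_\CC C_i$ of graded $R$-modules has cohomology
$$H^j(C)=\bigoplus_{j_1+\dots+j_m=j}M_1^{j_1}\otimes\dots\otimes M_m^{j_m}.$$

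Let $K$ be the Koszul complex on multihomogeneous generators of $\pp$, and put
$\mathfrak a=\sum\mathfrak a_iR$. The complex $C$ has a finite filtration whose
quotients are sums of shifts of complexes $\check C(\mathfrak a)\otimes R_g$.
Here $\check C(\mathfrak a)$ is the extended \v Cech complex, and
$g=g_1\cdots g_m$ with $g_i\in R_i$ homogeneous of positive degree. As $W$
misses $\prod X_i$, we have $(\mathfrak a+\pp)R_g=R_g$. The cohomology of
$K\otimes\check C(\mathfrak a)\otimes R_g$ is $\mathfrak a$-torsion and is
killed by $\pp$, so it vanishes. Thus $K\otimes_RC$ is exact.

Because $K$ is self-dual up to shifts, $K\otimes_RC^\vee$ is exact too. Over
the regular local ring $\Lambda$, the complex $K_\pp$ is a direct sum of shifts
of a free resolution of $\kappa$. Hence
$\kappa\otimes^{\mathbf L}_\Lambda(C^\vee)_\pp=0$. Put
$T_j=(H^j(C)^\vee)_\pp$. We obtain a spectral sequence
$$E^2_{p,j}=\Tor_p^\Lambda(\kappa,T_j)\Longrightarrow0,\qquad
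d^r:E^r_{p,j}\to E^r_{p-r,\,j+r-1}.$$

\smallskip
{\it Step 2. The module $T_j$ has projective dimension at most $\nu-j$.}
Fix $j_1,\dots,j_m$ with $j_i\le n_i$ and sum $j$, and put
$S=\{i: j_i\le c_i\}$. For $i\notin S$ the graded pieces of $M_i^{j_i}$ are
finite dimensional, by concavity. Therefore
$$\Big(\bigotimes_iM_i^{j_i}\Big)^\vee
=M\otimes_\CC\bigotimes_{i\notin S}(M_i^{j_i})^\vee,
\qquad M:=\Big(\bigotimes_{i\in S}M_i^{j_i}\Big)^\vee .$$
Nonzero elements of $R_i$ are units in $\Lambda$, and inverting them turns
$(M_i^{j_i})^\vee$ into a vector space over $\operatorname{Frac}R_i$. So the
localization at $\pp$ of the module on the left is a direct sum of copies of
$(M\otimes_{R_S}\Lambda_S)\otimes_{\Lambda_S}\Lambda$. The global dimension of
$\Lambda_S$ is $\dim\Lambda_S$. By flatness and \eqref{E:dim}, the projective
dimension in question is at most
$$\sum_{i\in S}(n_i-c_i)\le\sum_{i\in S}(n_i-j_i)\le\nu-j .$$

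\smallskip
{\it Step 3. The contradiction.}
By Step 2, $E^2_{r,\,\nu-r+1}=0$ for all $r\ge2$. No nonzero differential
enters or leaves the position $(0,\nu)$, so $\kappa\otimes T_\nu=0$. But
$T_\nu$ is projective over a local ring, hence free. Thus $T_\nu=0$.

On the other hand, $X_i\ne\emptyset$ gives
$H^{n_i}(Z_i\setminus X_i,\OO(t))=0$ by the theorem of Lichtenbaum and Kleiman
(\cite{Kl}). So $M_i^{n_i}$ surjects onto $\bigoplus_tH^{n_i}(Z_i,\OO(t))$.
Dually, $(M_i^{n_i})^\vee$ contains $\bigoplus_tH^0(Z_i,\omega_{Z_i}(t))$. The
dualizing sheaf $\omega_{Z_i}$ is torsion free of rank one, so
$(M_i^{n_i})^\vee$ contains a copy of $R_i$. Then $H^\nu(C)^\vee$ contains a
copy of $R$, and $T_\nu\ne0$.
\end{proof}

Taking for $W$ the small diagonal and using Lemma \ref{L:concave}, we get a
qualitative statement that allows partial positivity.

\begin{cor}
Let $X_1,\dots,X_m$ be nonempty regularly embedded closed subschemes of a
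projective variety $Y$, of codimensions $c_i\ge1$, with $b_i$-ample normal
bundles. If $\sum(c_i+b_i)\le\dim Y$, then $\bigcap X_i\ne\emptyset$.
\end{cor}

\section{\rm Proper intersections}

\begin{setup}\label{S:2} {\bf Setting up.}
From here on $Z$, $X_i$, $c_i$, $N_i$ are as in Theorem \ref{T:main}, and $I_i$
is the ideal of $X_i$. We assume $\sum c_i=n$ unless stated otherwise. We fix
an ample divisor $A$ on $Z$.

Let $D$ be an effective Cartier divisor on a projective variety and let
$M\ge1$. Normalize the variety in the field generated by $M$-th roots of local
equations of $D$ on a finite open cover. On the resulting finite cover, the
pull-back of $D$ is $M$ times an effective Cartier divisor. We call this a
{\it root cover}.

Given positive integers $a_1,\dots,a_m$, called {\it weights}, put
$$\Pi=\prod a_i^{c_i},\qquad \ell=\prod a_i,\qquad J=\sum I_i^{\ell/a_i}.$$
Let $\mu_0:Z_0\to Z$ be the normalized blow-up of $J$. Define the
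$\QQ$-divisor $E_0$ by $J\OO_{Z_0}=\OO(-\ell E_0)$. Take a root cover of $Z_0$,
blow up the $I_i$ and resolve. This gives a generically finite surjection
$\mu:Z'\to Z$ through $Z_0$, with $Z'$ smooth and projective, such that

(i) $E_0$ pulls back to an effective Cartier divisor $E$;

(ii) $I_i\OO_{Z'}=\OO(-G_i)$ with $G_i\ge a_iE$;

(iii) the divisors $G_i-a_iE$ have no common point.

\noindent If $\bigcap X_i=\emptyset$, then $E=0$. The next lemma and
proposition make no assumption on $\bigcap X_i$.
\end{setup}

\begin{lem}\label{L:twist}
Let $X\subsetneq Y$ be a closed subscheme of a projective variety, with ideal
$I$, such that $I/I^2$ is a quotient of a bundle $\NN^*$. Let $T$ be an
effective Cartier divisor on $Y$. Let $Y^+$ be the blow-up of
$I'=I+\OO(-T)$, and let $X^+\subset Y^+$ be defined by the ideal
$I^+=I\cdot(I'\OO_{Y^+})^{-1}$.

(1) The map $X^+\to X$ is a closed immersion, and $I^+/(I^+)^2$ is a quotient
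of $\NN^*(T)|_{X^+}$.

(2) A valuation $v$ of $\CC(Y)$ has its centre in $X^+$ if and only if
$v(I)>v(T)$.
\end{lem}
\begin{proof}
Work over an affine open set $\operatorname{Spec}B$ where $T$ has equation $t$.
Outside the chart $\operatorname{Spec}B[I/t]$, the ideal $I'\OO_{Y^+}$ is
locally generated by an element of $I$, so $I^+$ is the unit ideal. On the
chart, $I^+$ is generated by $I/t$. Hence $B[I/t]/I^+$ is a quotient of $B/I$.
Since $I^2/t\subset(I^+)^2$, the map $f\mapsto f/t$ induces a surjection
$(I/I^2)(T)|_{X^+}\to I^+/(I^+)^2$. The centre of $v$ lies in $X^+$ exactly
when $v(f/t)>0$ for all $f\in I$.
\end{proof}

\begin{prop}\label{P:notbig}
Let $H_i$ be nef $\QQ$-divisors on $Z$ such that every
$N_i\langle-H_i\rangle$ is nef. Then, for any weights, at least one of the
divisors $\mu^*H_i-a_iE$ is not big.
\end{prop}
\begin{proof}
Suppose they are all big. Then so are the divisors
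$\mu_0^*(H_i-\delta A)-a_iE_0$, for a small rational $\delta>0$. So for a
suitable $M\ge1$ there are effective divisors $D_i\in|M(H_i-\delta A)|$ with
$\mu_0^*D_i\ge Ma_iE_0$. For every valuation $v$ this gives
\begin{equation}\label{E:val}
v(D_i)\ge Ma_i\min_j\frac{v(I_j)}{a_j}.
\end{equation}

We claim that the multiplicity $e$ of $D_i$ along $X_i$ is less than $M$. The
leading term of an equation of $D_i$ is a nonzero section of
$\Sym^eN_i^*\otimes\OO(D_i)$. The dual of this bundle is numerically
$$\Sym^e\big(N_i\langle-H_i\rangle\big)
\big\langle(e-M)H_i+M\delta A\big\rangle ,$$
which is ample if $e\ge M$. The dual of an ample bundle on a positive
dimensional projective variety has no nonzero section, so the claim holds.

Let $\pi_i:Y_i\to Z$ be a root cover with $\pi_i^*D_i=MT_i$. Apply Lemma
\ref{L:twist} to the subscheme $\pi_i^{-1}(X_i)$, the bundle $\pi_i^*N_i$ and
the divisor $T_i$. We obtain $X_i^+\subset Y_i^+$. The bundle
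$\pi_i^*N_i(-T_i)$ is ample, being numerically the finite pull-back of
$N_i\langle-H_i+\delta A\rangle$. By Lemma \ref{L:concave}, $X_i^+$ is
$c_i$-concave. If $v$ extends the order of vanishing along $X_i$ to $\CC(Y_i)$,
then $v(I_i)=1>e/M=v(T_i)$. So $X_i^+$ is not empty.

Let $W$ be an irreducible component of $Y_1^+\times_Z\dots\times_ZY_m^+$ that
dominates $Z$. It has dimension $n$ and dominates every $Y_i^+$. Hence
$\dim\pr_S(W)=n\ge\sum_{i\in S}c_i$ for all nonempty $S$. By Theorem
\ref{T:product}, there is a point $w\in W\cap\prod X_i^+$. Choose a divisorial
valuation $v$ of $\CC(W)$ centred at $w$. Lemma \ref{L:twist}(2) and
\eqref{E:val} give
$$\frac{v(I_i)}{a_i}>\frac{v(T_i)}{a_i}=\frac{v(D_i)}{Ma_i}
\ge\min_j\frac{v(I_j)}{a_j}\qquad\text{for every }i,$$
which is absurd.
\end{proof}

\begin{thm}\label{T:KT}
Suppose $\bigcap X_i$ is finite or empty. Let $H_i$ be nef $\QQ$-divisors such
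that every $N_i\langle-H_i\rangle$ is nef. Then
$(X_1\cdots X_m)^n\ge\prod(H_i^n)^{c_i}$.
\end{thm}
\begin{proof}
At each common point, the $n$ local equations of the $X_i$ form a regular
sequence. So $\lambda:=X_1\cdots X_m$ is the length of $\OO_Z/\sum I_i$.
Suppose $\lambda^n<\prod(H_i^n)^{c_i}$. For the positive real numbers
$a_i=(H_i^n)^{1/n}$ we have $\Pi>\lambda$, hence
\begin{equation}\label{E:weights}
H_i^n>\lambda a_i^n/\Pi\qquad\text{for all }i.
\end{equation}
These conditions are open and are unchanged when all $a_i$ are multiplied by
the same number. So they hold for some integer weights.

Let $J_q$ be the sum of the ideals $\prod I_j^{k_j}$ with $\sum a_jk_j\ge q$.
Give the weight $a_j$ to each of the $c_j$ local equations of $X_j$. Then
$J_q/J_{q+1}$ is generated over $\OO_Z/\sum I_i$ by the monomials of weight $q$
in these equations. Counting monomials, we find
$$\operatorname{length}(\OO_Z/J_q)\le
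\frac{\lambda q^n}{n!\,\Pi}+O(q^{n-1}).$$
For large and divisible $M$ it follows that
$$h^0\big(Z,\OO(MH_i)\otimes J_{Ma_i}\big)\ge
\Big(H_i^n-\frac{\lambda a_i^n}{\Pi}\Big)\frac{M^n}{n!}+o(M^n).$$
Now $J_q\OO_{Z'}\subset\OO(-qE)$. By \eqref{E:weights}, every
$\mu^*H_i-a_iE$ is big. This contradicts Proposition \ref{P:notbig}.
\end{proof}

\begin{rem}
One cannot strengthen the conclusion to
$X_1\cdots X_m\ge H_1^{c_1}\cdots H_m^{c_m}$. On $\PP^1\times\PP^1$, take two
distinct smooth curves of type $(1,1)$, with $H_1$ of type $(2,0)$ and $H_2$ of
type $(0,2)$. The hypotheses hold, while $X_1\cdot X_2=2$ and
$H_1\cdot H_2=4$.
\end{rem}

\section{\rm Excess intersections}

\begin{setup}\label{S:3} {\bf Setting up.}
We now allow $\bigcap X_i$ to have any dimension. Let $H$ be a nef
$\QQ$-divisor and let $a_i$ be weights such that every
$N_i\langle-a_iH\rangle$ is nef. Take $\mu:Z'\to Z$ and $E$ as in \ref{S:2}.
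After further root covers and a resolution, $\mu^*H$ is numerically equivalent
to a Cartier divisor $L$. On $E$ we have the nef bundles
$\EE_i=\mu^*N_i\otimes\OO(-a_iL)$.

For a bundle $\NN$ of rank $r$ and a variable $x$, write
$c_{\rm top}(\NN\langle x\rangle)=\sum_jc_j(\NN)x^{r-j}$. Put $\zeta=L-E$.
Define classes $p_k$ and $\gamma_k$ of codimension $k$ on $E$ by
$$p(x)=\prod_ic_{\rm top}(\EE_i\langle a_ix\rangle)=\sum_{k=0}^np_kx^{n-k},$$
$$\gamma(x)=\frac{p(x)-p(\zeta)}{x-\zeta}=\sum_{k=0}^{n-1}\gamma_kx^{n-1-k}.$$
In other words,
\begin{equation}\label{E:rec}
\gamma_0=p_0=\Pi,\qquad\gamma_{k+1}=p_{k+1}+\zeta\gamma_k .
\end{equation}
\end{setup}

\begin{setup}\label{S:facts} {\bf Three known results.}

(a) Let $\mathcal V$ be a nef bundle of rank $n$ on a projective variety. Every
effective $n$-cycle on the total space of $\mathcal V$ has intersection number
$\ge0$ with the zero section. For cones this is the theorem of Fulton and
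Lazarsfeld (\cite{FL2}; \cite{La}, 8.2). The general case follows by passing to
the normal cone.

(b) On a smooth projective $n$-fold, the volume is of class $C^1$ on the big
cone. Its derivative at a rational class $\xi$, in the direction of a prime
divisor $\Gamma$, is $n$ times the restricted volume (\cite{BFJ}, Theorem A and
Corollary C). In particular this derivative is at most $n\vol(\xi|_\Gamma)$.

(c) A big $\QQ$-divisor $\xi$ on a projective variety $\Gamma$ pulls back, on
suitable birational models, to $P+F$ with $P$ ample, $F$ effective, and
$P^{\dim\Gamma}$ arbitrarily close to $\vol(\xi)$. This is Fujita's
approximation theorem (\cite{La}, 11.4).
\end{setup}

We also need a weighted form of the excess intersection formula.

\begin{lem}\label{L:excess}
Let $Y$ be a variety with an effective Cartier divisor $D$. For $1\le i\le m$,
let $\iota_i:V_i\to Z_i$ be a regular embedding with normal bundle $\NN_i$, and
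let $g_i:Y\to Z_i$ be a morphism. Suppose the ideal of $g_i^{-1}(V_i)$ is
$\mathfrak b_i\cdot\OO(-a_iD)$, for ideals $\mathfrak b_i$ with
$\sum\mathfrak b_i=\OO_Y$. On $D$, put
$$q(x)=\prod_ic_{\rm top}(g_i^*\NN_i\langle a_ix\rangle),\qquad
\widetilde q(x)=\frac{q(x)-q(-D)}{x+D}.$$
Then $\iota_1^!\cdots\iota_m^![Y]=\widetilde q(0)\cap[D]$ in the Chow group of
$D$.
\end{lem}
\begin{proof}
Note that $\bigcap g_i^{-1}(V_i)$ has the same support as $D$. Both sides
commute with proper birational push-forward. So we may assume that each nonzero
$\mathfrak b_i$ is the ideal of a Cartier divisor $B_i$. Let $S$ be the set of
these indices.

Apply the excess intersection formula (\cite{Fu}, Theorem 6.3). For $i\in S$,
the operator $\iota_i^!$ is intersection with $B_i+a_iD$, followed by the top
Chern class of $g_i^*\NN_i/\OO(B_i+a_iD)$. For $i\notin S$, it is the top Chern
class of $g_i^*\NN_i$. Accordingly $q=uv$, where
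$$v(x)=\prod_{i\in S}\big(B_i+a_i(x+D)\big)$$
and $u(x)$ collects the twisted top Chern classes of these excess bundles. We
have
$$\iota_1^!\cdots\iota_m^![Y]=u(0)\cap\prod_{i\in S}(B_i+a_iD)\cdot[Y].$$
The $B_i$ have no common point. Expanding the product therefore gives
$u(0)\widetilde v(0)\cap[D]$, where $\widetilde u,\widetilde v$ are defined in
the same way as $\widetilde q$. For the same reason $v(-D)=\prod B_i$ acts as
zero. Since $\widetilde q=u\widetilde v+\widetilde u\,v(-D)$, the formula
follows.
\end{proof}

\begin{lem}\label{L:positive}
In the situation of \ref{S:3} the following hold.

(1) $\deg\mu\cdot(X_1\cdots X_m)=\sum_{k=0}^{n-1}\gamma_kL^{n-1-k}\cdot E$.

(2) $p_k\cdot V\ge0$ and $\gamma_k\cdot V\ge0$ for every $k$-dimensional
subvariety $V\subset E$.
\end{lem}
\begin{proof}
(1) Apply Lemma \ref{L:excess} with $Y=Z'$, $D=E$, $g_i=\mu$ and the embeddings
$X_i\subset Z$. Here $q(x)=p(x+L)$, so $\widetilde q(0)=\gamma(L)$.

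(2) For $r\ge0$, let $h$ be the hyperplane class of $\PP^r$. On $V\times\PP^r$
consider the nef bundle $\mathcal V=\bigoplus\EE_i(a_ih)$ of rank $n$. Its top
Chern class is $p(h)$. For $r=n-k$ this class has degree $p_k\cdot V$, which is
nonnegative by \ref{S:facts}(a).

Now take $r=n-1-k$. Let $Y$ be the total space of the line bundle
$\mathcal L=\OO(h-\zeta)$ on $V\times\PP^r$, and let $D$ be its zero section.
Then $\dim Y=n$. On $E$ we have maps
$$\OO(a_iE)\to\OO(G_i)\to\mu^*N_i ,$$
the second of which is the inclusion of a subbundle. By \ref{S:2}(iii), the
composites have no common zero. After twisting they become maps
$\mathcal L^{a_i}\to\EE_i(a_ih)$.

Sending $y\in\mathcal L$ to the image of $y^{\otimes a_i}$ defines a morphism
$g_i$ from $Y$ to the total space of $\EE_i(a_ih)$. The morphism
$g=(g_i):Y\to\mathcal V$ is finite. Apply Lemma \ref{L:excess} to the $g_i$ and
the zero sections. This time $q(x)=p(x+h)$ and $D|_D=h-\zeta$, so
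$\widetilde q(0)=\gamma(h)$. Hence the intersection number of $g_*[Y]$ with the
zero section of $\mathcal V$ is
$$\gamma(h)\cdot[V\times\PP^r]=\gamma_k\cdot V .$$
It is nonnegative by \ref{S:facts}(a).
\end{proof}

\begin{prop}\label{P:volume}
If $L-E$ is not big, then
$$\Pi\,L^n\le\sum_{k=0}^{n-1}\gamma_kL^{n-1-k}\cdot E .$$
\end{prop}
\begin{proof}
We use Lemma \ref{L:positive}(2) in the following form. On a projective variety
mapping to $E$, the product of $p_k$ or $\gamma_k$ with nef classes and an
effective cycle has nonnegative degree. This follows from the projection
formula, after approximating the nef classes by ample ones. In particular each
term on the right above is nonnegative, so we may assume that $L$ is big.

Let $\Gamma$ be a component of $E$, let $t\in[0,1]$ be rational, and put
$\xi=L-tE=(1-t)L+t\zeta$. We first prove
\begin{equation}\label{E:restricted}
\Pi\vol(\xi|_\Gamma)\le\sum_{k=0}^{n-1}\binom{n-1}{k}t^k(1-t)^{n-1-k}\,
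\gamma_kL^{n-1-k}\cdot\Gamma .
\end{equation}
This is clear unless $\xi|_\Gamma$ is big. In that case write $\xi=P+F$ on a
model $\Gamma'$ as in \ref{S:facts}(c). For $k+l\le n-1$, put
$$b(k,l)=\gamma_kP^lL^{n-1-k-l}\cdot\Gamma' .$$
If $l\ge1$, the effectivity of $F$ and \eqref{E:rec} give
\begin{align*}
b(k,l)&\le\big((1-t)L+t\zeta\big)\gamma_kP^{l-1}L^{n-1-k-l}\cdot\Gamma'\\
&\le(1-t)\,b(k,l-1)+t\,b(k+1,l-1).
\end{align*}
Start from $b(0,n-1)=\Pi P^{n-1}$ and iterate $n-1$ times. Letting $P^{n-1}$
tend to $\vol(\xi|_\Gamma)$, we get \eqref{E:restricted}.

Let $\tau=\sup\{t:L-tE\text{ is big}\}$. Then $\tau\le1$ and
$\vol(L-\tau E)=0$. Sum \eqref{E:restricted} over the components of $E$, with
their multiplicities. By \ref{S:facts}(b) and continuity, for $0<t<\tau$ we have
$$-\Pi\,\frac{d}{dt}\vol(L-tE)\le
n\sum_{k=0}^{n-1}\binom{n-1}{k}t^k(1-t)^{n-1-k}\,\gamma_kL^{n-1-k}\cdot E .$$
The integral of the left side over $[0,\tau]$ is $\Pi L^n$. The right side is
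nonnegative on $[0,1]$, and
$n\binom{n-1}{k}\int_0^1t^k(1-t)^{n-1-k}dt=1$ for every $k$. This gives the
inequality.
\end{proof}

\begin{thm}\label{T:Bezout}
Assume only $c=\sum c_i\le n$. Let $H$ be a nef $\QQ$-divisor and let
$\varepsilon_i$ be positive rational numbers such that every
$N_i\langle-\varepsilon_iH\rangle$ is nef. Then
$$X_1\cdots X_m\cdot H^{n-c}\ge
\varepsilon_1^{c_1}\cdots\varepsilon_m^{c_m}H^n .$$
\end{thm}
\begin{proof}
First let $c=n$. Dividing $H$ by a positive integer and multiplying the
$\varepsilon_i$ by it changes nothing. So we may assume that
$\varepsilon_i=a_i$ are integers, as in \ref{S:3}. Proposition \ref{P:notbig},
applied to $H_i=a_iH$, shows that $L-E$ is not big. By Proposition
\ref{P:volume} and Lemma \ref{L:positive}(1),
$$\deg\mu\cdot\Pi\,H^n=\Pi\,L^n\le\deg\mu\cdot(X_1\cdots X_m).$$

Now let $c<n$. Fix a rational $\delta>0$ and an integer $k>0$ such that
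$k(H+\delta A)$ is very ample. Add to the $X_i$ a further $n-c$ smooth
irreducible members of $|k(H+\delta A)|$, each with $\varepsilon=k$. The first
case yields
$$X_1\cdots X_m\cdot(H+\delta A)^{n-c}\ge
\varepsilon_1^{c_1}\cdots\varepsilon_m^{c_m}H^n .$$
It remains to let $\delta$ tend to $0$.
\end{proof}

This is part (1) of Theorem \ref{T:main}, and Theorem \ref{T:KT} is part (2).

\begin{exmp}\label{E:sharp}
Let $H$ be very ample on $Z$, and let $X_i$ be the intersection of $c_i$
general members of $|d_iH|$. Then $N_i=\OO(d_iH)^{\oplus c_i}$. With
$\varepsilon_i=d_i$, equality holds in Theorem \ref{T:main}(1). If $c=n$ and
$H_i=d_iH$, equality holds in (2) as well.

Nefness of the untwisted normal bundles gives no positive bound. Two general
planes from opposite families on a smooth 4-dimensional quadric have globally
generated normal bundles and are disjoint.
\end{exmp}

\begin{setup} {\bf Open problem.}
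Does Theorem \ref{T:main}(2) hold when $\bigcap X_i$ has positive dimension and
the $H_i$ are not proportional? Proposition \ref{P:notbig} is valid in that
generality. What we lack is a version of Proposition \ref{P:volume} that treats
several polarizations at once.
\end{setup}

\begin{thebibliography}{BDM}
\bibitem[BDM]{BDM} D. Barlet, L. Doustaing, J. Magn\'usson, {\it La conjecture
de R. Hartshorne pour les hypersurfaces lisses de $\PP^n$}, J. Reine Angew.
Math. {\bf 457} (1994).
\bibitem[BPS]{BPS} D. Barlet, T. Peternell, M. Schneider, {\it On two
conjectures of Hartshorne's}, Math. Ann. {\bf 286} (1990).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, {\it Differentiability of
volumes of divisors and a problem of Teissier}, J. Algebraic Geom. {\bf 18}
(2009).
\bibitem[Fu]{Fu} W. Fulton, {\it Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem[FL1]{FL1} W. Fulton, R. Lazarsfeld, {\it Positivity and excess
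intersection}, in Enumerative Geometry and Classical Algebraic Geometry, Progr.
Math. {\bf 24}, Birkh\"auser, 1982.
\bibitem[FL2]{FL2} W. Fulton, R. Lazarsfeld, {\it Positive polynomials for
ample vector bundles}, Ann. of Math. {\bf 118} (1983).
\bibitem[Ha1]{Ha1} R. Hartshorne, {\it Cohomological dimension of algebraic
varieties}, Ann. of Math. {\bf 88} (1968).
\bibitem[Ha2]{Ha2} R. Hartshorne, {\it Ample Subvarieties of Algebraic
Varieties}, Lecture Notes in Math. {\bf 156}, Springer, 1970.
\bibitem[Kl]{Kl} S. Kleiman, {\it On the vanishing of $H^n(X,\mathcal F)$ for
an $n$-dimensional variety}, Proc. Amer. Math. Soc. {\bf 18} (1967).
\bibitem[La]{La} R. Lazarsfeld, {\it Positivity in Algebraic Geometry I, II},
Springer, 2004.
\bibitem[Lu]{Lu} M. L\"ubke, {\it Beweis einer Vermutung von Hartshorne f\"ur
den Fall homogener Mannigfaltigkeiten}, J. Reine Angew. Math. {\bf 316} (1980).
\bibitem[Pe]{Pe} T. Peternell, {\it Submanifolds with ample normal bundles and
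a conjecture of Hartshorne}, Contemp. Math. {\bf 496} (2009).
\end{thebibliography}

\end{document}
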